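\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\ud}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\title{On the short-distance scaling laws of the Fermi gas with Ter-Martirosyan--Skornyakov interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

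\begin{abstract}
For the three-dimensional gas of equal-mass spin-$\frac12$ fermions with zero-range interaction we prove the predicted correspondence between short-distance correlations and few-body energies in a harmonic trap. The result holds for clusters of every size, at every scattering length, chemical potential and positive temperature, and in the thermodynamic limit. The probability that a ball of radius $r$ contains at least $n$ particles of one spin and $m$ of the other is $r^{2\Delta^*}$ up to logarithms. Here $\Delta^*$ is the least energy of a trapped unitary cluster with at least that many particles of each spin. For an isolated cluster the exponent is twice its own trap energy, with no logarithms. For three fermions this is the anomalous exponent $8.545\ldots$ that underlies the three-body contact. The upper bounds also hold at zero temperature. They rest on a local form of stability for zero-range interactions.
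\end{abstract}

\noindent{\bf Keywords:} Point interactions, Ter-Martirosyan--Skornyakov Hamiltonians, unitary Fermi gas, three-body contact, state--operator correspondence.

\section{Introduction}

The name Ter-Martirosyan--Skornyakov (TMS) is attached to Hamiltonians for particles that move freely as long as no two of them coincide. The interaction enters only through the behaviour $|x-y|^{-1}-a^{-1}$ of the wave function when two particles meet, $a$ being the scattering length. Ultra-cold gases of fermionic atoms in two spin states realise this model with great accuracy, including the scale-invariant \emph{unitary} case $a=\infty$.

The TMS condition concerns pairs. What happens when three or more particles come together has to be deduced from it. For two fermions and a third particle, this question lies behind the self-adjointness problem analysed by Michelangeli and Ottolini \cite{MO1,MO2}. For a gas it takes the following form.
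\begin{itemize}
\item[1.] One places $n$ spin-up and $m$ spin-down fermions with $a=\infty$ in an isotropic harmonic trap. Their ground state energy, in units of the trap quantum, is a pure number $\Delta_{n,m}$. For instance $\Delta_{1,1}=2$ and $\Delta_{2,1}=4.2727\ldots$, whereas free fermions would give $3$ and $11/2$.
\item[2.] Physical arguments \cite{Tan04,WC2,NS} predict that in a macroscopic gas, whatever its density, temperature and scattering length, such a cluster is found in a ball of radius $r\to0$ with probability of order $r^{2\Delta_{n,m}}$. This is one form of the \emph{state--operator correspondence}.
\item[3.] The mathematical problem is to prove this with constants independent of the volume. One must show that the surrounding gas neither produces a stronger singularity nor cancels the predicted one.
\end{itemize}

In this work we solve the problem at every positive temperature, and prove the upper bounds at zero temperature as well. No small parameter is involved. Two questions are left open: the lower bound at zero temperature, and a few-body inequality, known only numerically, that is needed to single out the three-body exponent when the triple is not required to be isolated.

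Section~\ref{sec:history} recalls earlier work, and Section~\ref{sec:model} contains the model and the results. Section~\ref{sec:tools} collects the energy estimates and the localisation formulas. In Section~\ref{sec:local} we prove that the gas is locally stable, so that large clusters are very rare. In Section~\ref{sec:asym} we descend from large clusters to small ones and then prove the lower bound. Section~\ref{sec:end} discusses the three-body contact. Facts on the quadratic form are proved in Appendix~\ref{app}.

\section{A retrospective on collisions of three or more particles}\label{sec:history}

The contact condition goes back to Bethe and Peierls \cite{BP}, and its use in the three-body problem to Skornyakov and Ter-Martirosyan \cite{STM}. Minlos and Faddeev \cite{MF} recognised that for bosons it does not determine the behaviour at triple collisions. The many-body quadratic form was introduced by Dell'Antonio, Figari and Teta \cite{DFT}; see also \cite{FT}. For the $2+1$ fermionic system, the relation between singularities at the triple collision and self-adjoint realisations was worked out in \cite{CDFMT,MO1,MO2}.

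Moser and Seiringer proved stability for $N+1$ and for $2+2$ fermions \cite{MS1,MS2}, and established Tan's two-body relations for the $N+1$ system. Very recently Goto \cite{Goto} proved stability for all particle numbers at equal masses, together with the thermodynamic limit of the ground state energy. His lower bound is the only many-body input we use. It controls the total energy, and so it does not by itself detect the rare local events studied here.

On the physical side, anomalous three- and four-body exponents appeared in the work of Petrov, Salomon and Shlyapnikov \cite{PSS} and of Tan \cite{Tan04}. Their link with the trap was developed by Tan, by Werner and Castin \cite{WC1,WC2}, and by Nishida and Son \cite{NS}. Werner and Leyronas \cite{WL} defined the three-body contact through the law $N_3(\varepsilon)\sim C_3\varepsilon^{2s+2}$, $s=\Delta_{2,1}-\frac52$, for the number of triples of size less than $\varepsilon$. This contact has just been measured, with the result $s=1.77(7)$ \cite{Heintze}. To our knowledge, no such law for three or more particles has been proved for the TMS gas.

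Several classical ideas enter the proof. They are the local exclusion principle of Dyson and Lenard \cite{DL}, Ruelle's comparison of nested regions \cite{Ruelle}, geometric localisation in Fock space \cite{Lewin}, energy--entropy inequalities \cite{FV}, and Gaussian frequency functions \cite{Poon}. The lower bound is a quantitative version of the fact that a thermal state is separating.

\section{The TMS Fermi gas at positive density}\label{sec:model}

\subsection{The Hamiltonian}

Consider $n$ spin-up and $m$ spin-down particles, $k=n+m$, with positions $z_i\in\R^3$ and free Hamiltonian $\Hf=-\sum_i\nabla_i^2$. For $i$ up and $j$ down, let $\gamma_{ij}$ be the restriction to the hyperplane $\{z_i=z_j\}$, and let $\gamma=(\gamma_{ij})$. Put $G=(\Hf+1)^{-1}$. Let $\cD$ be the space of functions
\[
\psi=\phi+G\gamma^*\xi,\qquad \phi\in H^1(\R^{3k}),\qquad \xi=(\xi_{ij}),\quad\xi_{ij}\in H^{1/2}(\R^{3k-3}),
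\]
with no symmetry imposed for the moment. The $\xi_{ij}$ are the \emph{charges} of $\psi$. The TMS form at unitarity is $Q[\psi]=\|\phi\|_{H^1}^2-\|\psi\|^2+\mathcal T[\xi]$, where
\[
\mathcal T[\xi]=\lim_{M\to\infty}\big(c_M\|\xi\|^2-\langle\gamma^*\xi,G\,\mathbf 1_{\Hf\le M}\,\gamma^*\xi\rangle\big),\qquad c_M=\frac{\sqrt{M/2}}{4\pi^2}.
\]
By dominated convergence this is the usual charge form, which is bounded on $H^{1/2}$; see \cite{DFT} and \cite[(1.3)--(1.7)]{Goto}. Expanding the square, with $\psi^M=\mathbf 1_{\Hf\le M}\psi$, gives
\begin{equation}\label{cutoff}
Q[\psi]=\lim_{M\to\infty}\big(\|\Hf^{1/2}\psi^M\|^2-2\re\langle\xi,\gamma\psi^M\rangle+c_M\|\xi\|^2\big).
\end{equation}
The form at inverse scattering length $\alpha\in\R$ is $Q_\alpha[\psi]=Q[\psi]-\frac{\alpha}{8\pi}\|\xi\|^2$.

Let $\mathcal H_{n,m}$ be the space of $L^2$-functions antisymmetric within each species. Goto's theorem \cite[Theorem 1.1]{Goto} states that on $\cD\cap\mathcal H_{n,m}$ one has $Q\ge0$ and $Q_\alpha\ge-4\alpha^2nm/(n+m)$ for $\alpha>0$. Optimising in $\alpha$,
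\begin{equation}\label{goto}
Q[\psi]\ge0,\qquad\|\xi\|^2\le16\pi\sqrt{k\,Q[\psi]}\,\|\psi\|.
\end{equation}
The form $Q_\alpha$ is closable on $\mathcal H_{n,m}$ (Appendix~\ref{app}). We call $H_\alpha$ the operator of its closure on the Fock space $\cF=\bigoplus\mathcal H_{n,m}$, and write $H$ when $\alpha=0$. For a bounded open set $\Lambda$, the Dirichlet Hamiltonian $H_{\alpha,\Lambda}$ on $\cF_\Lambda$ is obtained by closing $Q_\alpha$ on the core functions of Appendix~\ref{app} that are supported in $\Lambda$. We set
\[
\cK=H_{\alpha,\Lambda}-\mu N,\qquad \mu N:=\mu_\uparrow N_\uparrow+\mu_\downarrow N_\downarrow,\qquad N=N_\uparrow+N_\downarrow.
\]
For $T>0$ the state of the gas is $e^{-\cK/T}/\tr e^{-\cK/T}$. For $T=0$ it is any density matrix supported on the ground states of $\cK$. We write $\PP$ and $\EE$ for the resulting law of the positions.

\subsection{Main results}

For a configuration $X$ let $|X|^2=\sum_{z\in X}|z|^2$. Define
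\[
\Delta_{n,m}=\tfrac12\inf\operatorname{spec}\,(H+|X|^2)\big|_{\mathcal H_{n,m}},\qquad
\Delta^*_{n,m}=\min_{n'\ge n,\;m'\ge m}\Delta_{n',m'}.
\]
By Corollary~\ref{cor:energy} below, the Gibbs state exists, $2\Delta_{n,m}$ is a positive eigenvalue, and only finitely many $\Delta_{n,m}$ lie below any given number.

Let $B_R$ be the ball of radius $R$ about the origin, and assume $B_1\subset\Lambda$. Let $X_{n,m}$ consist of the $n$ up and $m$ down particles nearest to the origin, with $|X_{n,m}|=\infty$ if there are not enough particles. Put
\begin{align*}
P_{n,m}(r)&=\PP\big(|X_{n,m}|\le r\big),\\
I_{n,m}(r,R)&=\PP\big(|X_{n,m}|\le r\text{ and no other particle lies in }B_R\big).
\end{align*}
The probability that $B_r$ contains at least $n$ up and $m$ down particles lies between $P_{n,m}(r)$ and $P_{n,m}(\sqrt k\,r)$. Throughout, $c$ and $C$ are positive constants that may depend on $\alpha,\mu_\uparrow,\mu_\downarrow,T,n,m$, but \emph{never on $\Lambda$}.

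\begin{theorem}\label{thm:main}
Let $\alpha,\mu_\uparrow,\mu_\downarrow\in\R$, $T\ge0$ and $n+m\ge1$. The following hold for $r\le c$.
\begin{itemize}
\item[(i)] One has $P_{n,m}(r)\le C\,r^{2\Delta^*_{n,m}}|\ln r|^C$. If $T>0$, also $P_{n,m}(r)\ge c\,r^{2\Delta^*_{n,m}}$.
\item[(ii)] Suppose that $\Delta_{n',m'}>\Delta_{n,m}$ whenever $n'\ge n$, $m'\ge m$ and $(n',m')\ne(n,m)$. Then the contact
\[
\mathcal C_{n,m}=\lim_{r\to0}r^{-2\Delta_{n,m}}P_{n,m}(r)
\]
exists and is at most $C$. If $T>0$, it is at least $c$.
\item[(iii)] For every sufficiently small $R$, with constants now depending on $R$, one has $I_{n,m}(r,R)\le C\,r^{2\Delta_{n,m}}$. If $T>0$, also $I_{n,m}(r,R)\ge c\,r^{2\Delta_{n,m}}$.
\end{itemize}
The laws $\PP$ are tight as $\Lambda\nearrow\R^3$, and (i)--(iii) hold for each of their limit points.
\end{theorem}

The upper bounds depend on the next result, in which $N(B)$ is the number of particles in $B$. The choice of the origin plays no role in it.

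\begin{theorem}[Local stability]\label{thm:local}
Let $w$ be a function of the configuration with $0\le w\le1$ and bounded gradient. For $0<R\le1$,
\begin{equation}\label{local}
\EE\big[w^2N(B_{R/2})^{5/3}\big]\le C\big(\EE[w^2]+R^2\,\EE|\nabla w|^2+e^{-c/R^2}\big).
\end{equation}
Consequently, for every $A$ there are $K$ and $C_A$ such that $\PP(N(B_r)\ge K)\le C_A\,r^{A}$ for $r\le1$.
\end{theorem}

\section{Energy estimates and localisation}\label{sec:tools}

\subsection{Consequences of stability}

The kinetic energy of a TMS state is infinite. The following bound replaces it.

\begin{proposition}\label{prop:momentum}
Let $\psi\in\cD\cap\mathcal H_{n,m}$ be normalised and let $E=Q[\psi]$. The mean number $\mathcal N(P)$ of particles with momentum $|p|\ge P$ satisfies $\mathcal N(P)\le C\sqrt{kE}/P$, with an absolute constant $C$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the one-particle projection onto $P\le|p|<2P$. For a set $I$ of up particles put $\psi_I=\prod_{i\in I}\Pi_i\prod_{i\notin I}(1-\Pi_i)\psi$, the products running over up particles. Since $\Pi_iG\gamma_{ij}^*\xi_{ij}\in H^1$, we have $\psi_I\in\cD$. Its charges vanish for $i\in I$. For $i\notin I$ they are obtained from $\xi_{ij}$ by applying the projections of the other up particles.

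All these projections commute with $\Hf$, so \eqref{cutoff} gives
\[
\sum_IQ[\psi_I]=E+2\re\sum_{i,j}\langle\xi_{ij},\gamma_{ij}\Pi_i\psi\rangle.
\]
In $\psi_I$ the particles of $I$ are free, and the function is antisymmetric in the remaining particles of each spin. By \eqref{goto}, $Q[\psi_I]\ge P^2|I|\,\|\psi_I\|^2$.

Write $a,b$ for the up and down annihilation operators. Then
\[
\sum_{i,j}\|\gamma_{ij}\Pi_i\psi\|^2=\int\|b(x)\,a(\Pi\delta_x)\psi\|^2\,\ud x\le CP^3\mathcal N(P).
\]
Indeed, split $b(x)$ into momenta below and above $P$. The low part has norm at most $CP^{3/2}$, and so does $a(\Pi\delta_x)$. In each of the two terms the remaining factor counts particles with $|p|\ge P$.

Adding the same estimate for the down particles, we obtain
\[
P^2\big(\mathcal N(P)-\mathcal N(2P)\big)\le2E+CP^{3/2}\|\xi\|\,\mathcal N(P)^{1/2}.
\]
With \eqref{goto} this gives $\mathcal N(P)\le\frac43\mathcal N(2P)+C(EP^{-2}+\sqrt{kE}\,P^{-1})$. Since $\psi\in H^{1/4}$, we have $(4/3)^j\mathcal N(2^jP)\to0$, and iteration removes the first term. Finally, if $EP^{-2}>\sqrt{kE}\,P^{-1}$ then $\sqrt{kE}/P>k$, and the claim is trivial.
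\end{proof}

\begin{corollary}\label{cor:energy}
The following hold in the sense of forms.
\begin{itemize}
\item[(i)] One has $\pm(H_\alpha-H)\le\varepsilon H+C\varepsilon^{-1}N$ for $\varepsilon>0$, and
\begin{equation}\label{split}
H_\alpha-\mu N\ge\tfrac14H+\dG(c|p|^{1/2}-C).
\end{equation}
The operators $\cK$ and $H+|X|^2$ have trace-class heat semigroups on Fock space.
\item[(ii)] In a normalised $k$-particle state with $\langle H\rangle=E$, the mean number of particles having two others within distance $u$ is at most $Cu\sqrt{kE}$.
\item[(iii)] On states supported in $B_R$ one has $N^{5/3}\le C(R^2H+1)$.
\end{itemize}
\end{corollary}

\begin{proof}
The first bound in (i) is \eqref{goto}. Integrating Proposition~\ref{prop:momentum} gives $\dG(|p|^{1/2})\le C(H+N)$, hence \eqref{split}. The trace-class statements follow by comparison with these one-body operators.

Next, tile $\R^3$ by cubes $q$ of side $u$, and let $\pi_q$ be the projection onto the constant function on $q$. The Pauli principle gives $(N_{q,\sigma}-1)_+\le\dG_\sigma(\mathbf 1_q-\pi_q)$ for each spin $\sigma$. The Poincar\'e inequality, applied to the momenta below $1/u$, gives $\sum_q(\mathbf 1_q-\pi_q)\le C\min(1,u^2p^2)$. Therefore
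\begin{equation}\label{cubes}
\sum_{q,\sigma}\big\langle(N_{q,\sigma}-1)_+\big\rangle\le Cu^2\int_0^{1/u}P\,\mathcal N(P)\,\ud P\le Cu\sqrt{kE}.
\end{equation}
Three times the left side bounds the mean number of particles in cubes with at least three particles. Averaging over translates of a grid of side $6u$ proves (ii).

For (iii) and large $k$, take $u=CRk^{-1/3}$ so that at most $k/4$ cubes meet $B_R$. The left side of \eqref{cubes} is then at least $k/2$.
\end{proof}

\subsection{Localisation in an equilibrium state}

Let $\iota$ be the map that regards a wave function as a function of two groups of particles, a \emph{cluster} $X$ and a \emph{remainder} $Y$. It is normalised so that
\[
\|w\iota\psi\|^2=\langle\psi,W^2\psi\rangle,\qquad W^2(Z)=\sum_{X\subset Z}w(X;Z\setminus X)^2.
\]
Call a real function $w(X;Y)$ \emph{separating} if it has the following properties. For each total particle number it is Lipschitz, and it vanishes when a particle of $X$ comes within some positive distance of an opposite-spin particle of $Y$. Moreover, $W$ is bounded and $\sum_X|\nabla w|^2$ grows at most polynomially in $N$.

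Let $\rho(Y)$ be the distance from the origin to the nearest particle of $Y$. Let $\widehat Q_\alpha$ be the form of $H_\alpha\otimes1+1\otimes H_{\alpha,\Lambda}$.

\begin{lemma}\label{lem:ims}
Let $\psi$ be in the form domain of $H_{\alpha,\Lambda}$.
\begin{itemize}
\item[(i)] If $w$ is separating, then $\widehat Q_\alpha[w\iota\psi]=\re Q_\alpha(W^2\psi,\psi)+\||\nabla w|\iota\psi\|^2$.
\item[(ii)] Let $w=\eta(X)\theta(Y)$ be Lipschitz and supported in $\{|X|\le R/2,\ \rho(Y)\ge R\}$, with $R\le1$. Let $v$ and $\chi$ be in the form domains of $H_\alpha$ and $H_{\alpha,\Lambda}$, with $w=1$ near the support of $v\otimes\chi$. Then $\iota^*(v\otimes\chi)$ is in the form domain of $H_{\alpha,\Lambda}$, has norm $\|v\|\|\chi\|$, and
\[
Q_\alpha(\iota^*(v\otimes\chi),\psi)=\widehat Q_\alpha(v\otimes\chi,w\iota\psi).
\]
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app}.

Let $\Omega$ be the square root of the density matrix of the gas. From now on, vectors are Hilbert--Schmidt operators $\Phi:\cF_\Lambda\to\mathfrak h\otimes\cF_\Lambda$, where $\mathfrak h$ is a cluster space or $\mathbb C$. The Liouvillian
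\[
\cL\Phi=(1\otimes\cK)\Phi-\Phi\cK
\]
commutes with operators on $\mathfrak h$, and $\cL\Omega=0$. The operators $H$, $H_\alpha$ and $N$ will act on $\mathfrak h$.

Let $\Xi=B\Omega$ with $B$ bounded, and suppose that $\cK\Xi$ and $\Xi\cK$ are Hilbert--Schmidt. Apply Lemma~\ref{lem:ims}(i) to $\Xi e_j$, where $(e_j)$ is an eigenbasis of $\cK$, and sum over $j$. For $\Phi=w\iota\Xi$ this gives
\begin{equation}\label{ims}
\langle\Phi,(H_\alpha-\mu N+\cL)\Phi\rangle=\re\langle\Phi,w\iota\cL\Xi\rangle+\||\nabla w|\iota\Xi\|^2.
\end{equation}
For $T>0$ the Liouvillian is unbounded below. The next lemma controls its negative part.

\begin{lemma}\label{lem:entropy}
Let $\Phi=V\Omega$ with $V:\cF_\Lambda\to\mathfrak h\otimes\cF_\Lambda$ bounded. Let $h$ be self-adjoint on $\mathfrak h$ with $T\ln\tr e^{-h/T}\le A$, where $A\ge0$; for $T=0$ this means $h\ge-A$. Then for $\sigma>0$
\[
\langle\Phi,(h+\cL)_-\Phi\rangle\le(A+\sigma)\|\Phi\|^2+T\|V\|^2e^{-\sigma/T}.
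\]
\end{lemma}

\begin{proof}
For $T=0$ we have $\cL\ge0$ on such vectors. For $T>0$, with $Z=\tr e^{-\cK/T}$,
\[
\langle\Phi,e^{-(h+\cL)/T}\Phi\rangle=Z^{-1}\|e^{-(h+\cK)/2T}V\|_{\rm HS}^2\le\|V\|^2e^{A/T}.
\]
Now use $x_-\le A+\sigma+Te^{-(x+A+\sigma)/T}$.
\end{proof}

We shall use in particular the operator $h_R$, the second quantisation of the compression to $B_R$ of the one-body operator in \eqref{split}. Jensen's inequality for compressions shows that $h_R$ satisfies the hypothesis of the lemma with $A=CR^3$.

\section{Local stability}\label{sec:local}

We want to remove all particles from a ball and compare energies. A cut that separates a tightly bound pair costs infinite energy, so it must adapt to the configuration. It must also cost less than the Fermi energy it releases. Put $\lambda(s)=\min(1,(s-1)_+)$.

\begin{lemma}\label{lem:cut}
For every $R>0$ there are separating functions $j_t(X;Y)$, $t\in[R,2R]$, and a function $\cE_R$ of the particles in $B_{4R}$, with the following properties.
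\begin{itemize}
\item[(i)] One has $\sum_Xj_t^2\le C/R$ and $\int\sum_Xj_t^2\,\ud t=1$. If $j_t\ne0$, then $X$ lies in $B_{3R}$ and contains all particles of $B_{R/2}$.
\item[(ii)] One has $\int\sum_X|\nabla j_t|^2\,\ud t\le\cE_R$.
\item[(iii)] For every $\varepsilon>0$, one has $\cE_R\le\varepsilon H+C_\varepsilon R^{-2}$ on states supported in $B_{24R}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Length scales.} Let $\delta_i$ be the distance from $z_i$ to the second nearest other particle, truncated at $R/20$. Then $|\nabla\delta_i|\le C$ and $|\delta_i-\delta_j|\le|z_i-z_j|$. Let $\zeta:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Put
\[
\nu=1+\sum_i\zeta(|z_i|/R)^2,\qquad\ell=\frac R{16\nu},\qquad
\cE_R=\frac CR\sum_{|z_i|\le3R}\frac1{\max(\delta_i,\ell)}.
\]
Since $|\nabla\nu|^2\le C\nu/R^2$, we have $|\nabla\ell|\le C$.

\emph{Choice of the radius.} Let
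\[
g_t=\lambda\Big(\ell^{-1}\min_i\big(\big||z_i|-t\big|+\delta_i\big)\Big).
\]
Let $M\le\nu$ be the number of particles in $B_{3R}$ with $\delta_i<2\ell$. The set of $t$ with $g_t\ne1$ has measure at most $4\ell M\le R/4$, and $|\nabla g_t|\le C/\ell$. So $\hat g_t=g_t/\|g\|_{L^2(R,2R)}$ satisfies
\[
\hat g_t^2\le C/R,\qquad\int|\nabla\hat g_t|^2\,\ud t\le\frac{CM}{R\ell}.
\]
Moreover,
\begin{equation}\label{near}
g_t\ne0\ \text{ and }\ \big||z_i|-t\big|\le3\delta_i\quad\Longrightarrow\quad\delta_i\ge\ell/4.
\end{equation}

\emph{Assignment of the particles.} Give the label $\sigma_i=0$ to the particles of $X$ and $\sigma_i=1$ to those of $Y$. Let $\vartheta(s)$ be $0$ for $s\le-1$, $\pi/2$ for $s\ge1$, and linear in between. Put $\vartheta_i^0=\vartheta((|z_i|-t)/\delta_i)$. For an up particle set $\vartheta_i=\vartheta_i^0$. For a down particle set
\[
\vartheta_j=\vartheta_j^0+\sum_{i\text{ up}}\lambda_{ij}\big(\tfrac\pi2\sigma_i-\vartheta_j^0\big),\qquad
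\lambda_{ij}=1-\lambda\big(4|z_i-z_j|/\delta_j\big).
\]
Thus a down particle follows an up particle that is very close to it. By the definition of $\delta_j$, at most one $\lambda_{ij}$ is non-zero for each $j$. Define
\[
J=\prod_i\cos\big(\vartheta_i-\tfrac\pi2\sigma_i\big),\qquad j_t=\hat g_tJ,
\]
where the product runs over all particles. Let $J_\uparrow$ be the product over the up particles only. Summing first over the down labels, and then over the up labels, gives
\[
\sum_\sigma J^2=1,\qquad
\sum_\sigma|\nabla J|^2=\sum_{i\text{ up}}|\nabla\vartheta_i|^2+\sum_{\sigma_\uparrow}J_\uparrow^2\sum_{j\text{ down}}|\nabla\vartheta_j|^2.
\]

Each $|\nabla\vartheta_i|$ is at most $C/\delta_i$. We claim that, where $J_\uparrow\neq0$, the angle $\vartheta_j$ is locally constant if $||z_j|-t|>3\delta_j$. This is clear for an up particle. For a down particle, an up particle $i$ with $\lambda_{ij}\ne0$ has $|z_i-z_j|<\delta_j/2$ and $\delta_i\le\frac32\delta_j$. So it lies on the same side of the sphere of radius $t$, at distance more than $\delta_i$ from it, and its label is forced. The claim follows, and it implies (i).

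By \eqref{near}, $j_t$ is Lipschitz and
\[
\int\hat g_t^2\sum_\sigma|\nabla J|^2\,\ud t\le\frac CR\sum_{|z_i|\le3R,\ \delta_i\ge\ell/4}\delta_i^{-1}.
\]
Together with the bound on $\nabla\hat g_t$ this proves (ii).

To see that $j_t$ is separating, suppose that $g_t\ne0$ and that an up particle $i$ and a down particle $j$ satisfy $|z_i-z_j|\le\ell/16$. If $\delta_j\ge\ell/4$, then $\lambda_{ij}=1$. Otherwise $||z_j|-t|>3\ell/4$, and both labels are forced by the side of the sphere. In both cases $J=0$ unless $\sigma_i=\sigma_j$.

\emph{The cost.} For $k$ particles we have $\ell\ge R/(16(k+1))$, and
\[
\max(\delta_i,\ell)^{-1}\le20R^{-1}+\int_{\min(\ell,R/20)}^{R/20}\mathbf 1_{\delta_i<u}\,u^{-2}\,\ud u.
\]
In a normalised state of energy $E$, Corollary~\ref{cor:energy}(ii) therefore gives
\[
\langle\cE_R\rangle\le CR^{-2}k+CR^{-1}\ln(k+2)\sqrt{kE}\le\tfrac\varepsilon2E+C_\varepsilon R^{-2}k\ln^2(k+2).
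\]
Corollary~\ref{cor:energy}(iii) absorbs the last term, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For $R'\ge R$ take the functions $j_t$ at scale $R'$, and put
\[
\Phi_t=wj_t\iota\Omega,\qquad e(R')=\int\langle\Phi_t,H\Phi_t\rangle\,\ud t.
\]
Combine \eqref{ims}, \eqref{split} and Lemma~\ref{lem:entropy}, with $h=h_{3R'}$ and $\sigma=R^{-2}$. Integrating in $t$, we get
\[
\tfrac14e(R')\le\EE|\nabla w|^2+\EE[w^2\cE_{R'}]+C(R'^3+R^{-2})\,\EE[w^2]+Ce^{-c/R^2}.
\]
At scale $8R'$ the cluster contains all particles of $B_{4R'}$ and lies in $B_{24R'}$. Hence Lemma~\ref{lem:cut}(iii) gives
\[
\EE[w^2\cE_{R'}]\le\varepsilon\,e(8R')+C_\varepsilon R'^{-2}\,\EE[w^2].
\]
Choose $4\varepsilon=8^{-4}$ and iterate over $R'=8^jR$. For fixed $\Lambda$ the sequence $e(8^jR)$ is eventually constant and finite. The resulting geometric series converges, and
\[
e(R)\le C\big(\EE|\nabla w|^2+R^{-2}\EE[w^2]+e^{-c/R^2}\big).
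\]
Now \eqref{local} follows from Corollary~\ref{cor:energy}(iii).

Let $\rho_K$ be the distance from the origin to the $K$-th nearest particle, and let $p(r)=\PP(\rho_K\le r)$. Take $w=1-\lambda(\rho_K/r)$ and $R=4r$ in \eqref{local}. This gives
\[
p(r)\le CK^{-5/3}\big(p(2r)+e^{-c/r^2}\big),\qquad r\le\tfrac14,
\]
with $C$ independent of $K$. If $CK^{-5/3}\le2^{-A-1}$, iteration yields $p(r)\le C_Ar^A$.
\end{proof}

\section{Short-distance asymptotics}\label{sec:asym}

\subsection{A differential inequality}

Fix $(n,m)$, write $\Delta=\Delta_{n,m}$, and take $\mathfrak h=\mathcal H_{n,m}$. By scaling,
\[
O_\tau:=H+\frac{|X|^2}{16\tau^2}\ge\frac\Delta{2\tau}.
\]
Put $e_\tau=e^{-|X|^2/8\tau}$. Given $R_*\le1$, let $\eta$ be a fixed smooth function of $|X|/R_*$ with values in $[0,1]$, equal to $1$ for $|X|\le R_*/4$ and to $0$ for $|X|\ge R_*/2$. Let $\theta(Y)\in[0,1]$ be Lipschitz and vanish when $\rho(Y)\le R_*$.

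\begin{lemma}\label{lem:gauss}
Let $\Xi=B\Omega$ be as in \eqref{ims}, with $\|B\|\le1$. Put $\Phi=e_\tau\eta\theta\iota\Xi$ and $f(\tau)=\|\Phi\|^2$. For $\tau\le R_*^2/16$,
\begin{align}
f'&\ge\Big(\frac\Delta\tau-\frac C{\sqrt\tau}\Big)f-C\mathcal R,\label{diff}\\
\langle\Phi,(H+|\cL|)\Phi\rangle&\le C\big(\tau^{-1}f(2\tau)+\mathcal R\big),\label{cacc}
\end{align}
where
\[
\mathcal R=\|\Phi\|\,\|e_\tau\eta\theta\iota\cL\Xi\|+\|e_\tau\eta|\nabla\theta|\iota\Xi\|^2+\tau^{-1}e^{-cR_*^2/\tau}+e^{-c/\sqrt\tau}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{ims} with $w=e_\tau\eta\theta$. The gradient of $e_\tau$ contributes $\||X|\Phi\|^2/16\tau^2=f'/4$, and all other terms on the right are bounded by $C\mathcal R$. Add $f'/4$ to both sides and use Corollary~\ref{cor:energy}(i) with $\varepsilon=\sqrt\tau$. With $h=\sqrt\tau\,O_\tau$ we obtain
\[
(1-2\sqrt\tau)\langle\Phi,O_\tau\Phi\rangle+\langle\Phi,(h+\cL)\Phi\rangle\le\tfrac12f'+C\tau^{-1/2}f+C\mathcal R.
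\]
The operator $h$ is unitarily equivalent to $(4\sqrt\tau)^{-1}(H+|X|^2)$. So Lemma~\ref{lem:entropy} applies with $A\le C$ and $\sigma=\tau^{-1/2}$. It allows us to replace $h+\cL$ by $|h+\cL|$, at the price of changing $C$.

Now \eqref{diff} follows from $O_\tau\ge\Delta/2\tau$. The bound \eqref{cacc} follows from $|\cL|\le|h+\cL|+h$ and $f'(\tau)\le C\tau^{-1}f(2\tau)$.
\end{proof}

\subsection{Upper bounds and existence of the contacts}

\begin{proposition}\label{prop:upper}
The upper bound in Theorem~\ref{thm:main}(i) holds. Under the hypothesis of (ii), the limit $\mathcal C_{n,m}$ exists and is at most $C$.
\end{proposition}

\begin{proof}
Fix $A>0$. We show that for all $(n,m)$
\begin{equation}\label{induct}
P_{n,m}(r)\le Cr^{2\min(A,\Delta^*_{n,m})}|\ln r|^C.
\end{equation}
For large $n+m$ this is Theorem~\ref{thm:local}. We proceed by downward induction on $n+m$.

Let $L(\tau)=\EE\,e^{-|X_{n,m}|^2/4\tau}$. For a given small $\tau$, use Lemma~\ref{lem:gauss} with
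\[
\Xi=\Omega,\qquad R_*=\sqrt\tau\,|\ln\tau|,\qquad\theta=\lambda(\rho(Y)/R_*).
\]
On the support of $\eta\theta$ the cluster is $X_{n,m}$. Hence $f(\tau)\le L(\tau)$ and $f'(\tau)\le L'(\tau)$, the cut-offs being held fixed when $f$ is differentiated.

Both $L-f$ and $\tau\mathcal R$ are at most
\[
C\epsilon(\tau):=C\big(P_{n+1,m}(3R_*)+P_{n,m+1}(3R_*)+\tau^A\big).
\]
Indeed, apart from terms smaller than any power of $\tau$, they come from configurations with $|X_{n,m}|\le R_*/2$ and a further particle in $B_{2R_*}$. So \eqref{diff} gives
\begin{equation}\label{mono}
\frac{\ud}{\ud\tau}\Big(\tau^{-\Delta}e^{2C\sqrt\tau}L(\tau)\Big)\ge-C'\tau^{-\Delta-1}\epsilon(\tau).
\end{equation}
By the induction hypothesis, $\epsilon(\tau)\le C\tau^\kappa|\ln\tau|^C$ with $\kappa=\min(A,\Delta^*_{n+1,m},\Delta^*_{n,m+1})$. Integrate \eqref{mono} from $\tau$ to a fixed small number, where $L\le1$. This yields $L(\tau)\le C\tau^{\min(\Delta,\kappa)}|\ln\tau|^C$. Since $P_{n,m}(r)\le e^{1/4}L(r^2)$, we have proved \eqref{induct}.

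Under the hypothesis of (ii) we may take $\kappa>\Delta$. The right side of \eqref{mono} is then integrable at $0$, so $\tau^{-\Delta}L(\tau)$ has a limit, which is at most $C$. Karamata's Tauberian theorem \cite[Section XIII.5]{Feller}, applied to the law of $|X_{n,m}|^2$, gives the existence of $\mathcal C_{n,m}$.
\end{proof}

For isolated clusters we need a bound that also covers certain perturbations of $\Omega$. Fix $R\le1/2$ and an integer $q_0>\Delta$. Put
\[
\theta_q=\lambda(4^q\rho(Y)/R),\qquad 0\le q\le q_0+1,
\]
and take $R_*=4^{-q_0-2}R$ in the definition of $\eta$. From now on constants may depend on $R$.

\begin{proposition}\label{prop:isolated}
Let $\tau_0\le R_*^2/32$. Let $\Xi=\varphi(\tau_0\cL)B\Omega$, with $\|B\|\le1$ and $\varphi$ in a bounded subset of $C_c^\infty(\R)$. Then $\Phi=e_\tau\eta\theta_1\iota\Xi$ satisfies, for $\tau\le\tau_0$,
\[
\|\Phi\|^2+\tau\langle\Phi,(H+|\cL|)\Phi\rangle\le C(\tau/\tau_0)^\Delta,
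\]
with $C$ independent of $\tau_0$ and $B$.
\end{proposition}

\begin{proof}
Writing $\varphi$ as a Fourier integral shows that $\Xi=B_1\Omega$ with $\|B_1\|\le C$. The vector $\tau_0\cL\Xi$ has the same form as $\Xi$, with $x\varphi(x)$ in place of $\varphi(x)$. Also $\Xi\cK$ is Hilbert--Schmidt, hence so is $\cK\Xi$, and Lemma~\ref{lem:gauss} applies.

Suppose that $\|e_\tau\eta\theta_{q+1}\iota\Xi\|^2\le C(\tau/\tau_0)^\kappa$ for all such $\Xi$. This is true for $q=q_0$ and $\kappa=0$. Since $\theta_q+|\nabla\theta_q|\le C\theta_{q+1}$, the error for $\theta=\theta_q$ satisfies $\mathcal R\le C\tau_0^{-1}(\tau/\tau_0)^\kappa$. Integrating \eqref{diff} from $\tau$ to $\tau_0$ gives the bound for $\theta_q$ with exponent $\kappa+\Delta/q_0$, as long as this is at most $\Delta$. Here we used $\Delta/q_0<1$.

After $q_0$ steps we reach $\theta_1$ with exponent $\Delta$. In the last step $\mathcal R\le C\tau^{-1}(\tau/\tau_0)^\Delta$, so \eqref{cacc} gives the energy bound.
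\end{proof}

\subsection{The lower bound}

Let $g$ be a normalised ground state of $H+|X|^2$ on $\mathcal H_{n,m}$. Let $g_\tau$ be its unitary dilation that is a ground state of $O_\tau$. Then
\begin{equation}\label{heat}
u_\tau=\tau^{-\Delta/2}e_\tau g_\tau\qquad\text{satisfies}\qquad\partial_\tau u_\tau=-Hu_\tau
\end{equation}
in the weak sense. This is the imaginary-time version of the known map between trapped and free motion \cite{WC2,NS}; it is verified in Appendix~\ref{app}. We shall insert this solution into an empty region of the gas and follow it towards $\tau=0$.

\begin{proposition}\label{prop:lower}
Let $T>0$ and let $R$ be sufficiently small. Then $\|e_\tau\eta\theta_0\iota\Omega\|^2\ge c\,\tau^\Delta$ for $\tau\le c$.
\end{proposition}

\begin{proof}
\emph{Step 1: inserting a cluster.} By Proposition~\ref{prop:upper} for $(1,0)$ and $(0,1)$, the ball $B_{2R}$ is empty with probability at least $1/2$ when $R$ is small. Thus $\|\theta_0\Omega\|^2\ge1/2$. By \eqref{ims} with an empty cluster, and Lemma~\ref{lem:entropy} with $\mathfrak h=\mathbb C$,
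\begin{equation}\label{hole}
\langle\theta_0\Omega,|\cL|\theta_0\Omega\rangle\le C.
\end{equation}
For a small $\tau_0$, to be chosen later, put
\[
v=\eta e_{\tau_0}g_{\tau_0},\qquad\Theta=\iota^*(v\otimes\theta_0\Omega).
\]
By Lemma~\ref{lem:ims}(ii), $\Theta=B\Omega$ with $\|B\|\le1$. Moreover $\|\Theta\|^2\ge c$ and $\langle\Theta,\cL\Theta\rangle\le C/\tau_0$. Lemma~\ref{lem:entropy} then gives $\langle\Theta,|\cL|\Theta\rangle\le C/\tau_0$.

By Chebyshev's inequality there is a function $\chi\in C_c^\infty(\R)$, independent of $\tau_0$ and $\Lambda$, with $\langle\Theta,\chi(\tau_0\cL)\Theta\rangle\ge c$. For $0<\tau\le\tau_0$ define
\[
\Xi_\tau=e^{(\tau-\tau_0)\cL}\chi(\tau_0\cL)\Theta,\qquad
F(\tau)=\langle\eta u_\tau\otimes\theta_0\Omega,\iota\Xi_\tau\rangle.
\]
Then $F(\tau_0)\ge c\,\tau_0^{-\Delta/2}$, and Proposition~\ref{prop:isolated} applies uniformly to the vectors $\Xi_\tau$.

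\emph{Step 2: $F$ is almost constant.} Let $\eta_1(X)$ be a smooth cut-off equal to $1$ near the support of $\eta$ and supported in $|X|\le R_*$. Put
\[
\Psi=\eta_1\theta_1\iota\Xi_\tau,\qquad\Phi=e_\tau\eta\Psi.
\]
Write $S(\cdot,\cdot)$ for the sesquilinear form of an operator $S$. By \eqref{heat} and Lemma~\ref{lem:ims}(ii),
\begin{align*}
F'(\tau)={}&H(\eta u_\tau\otimes\theta_0\Omega,\Psi)-H(u_\tau\otimes\theta_0\Omega,\eta\Psi)\\
&+\tau^{-\Delta/2}\,(H_\alpha-H-\mu N+\cL)(g_\tau\otimes\theta_0\Omega,\Phi).
\end{align*}

The form $H$ is local, and $\eta=1$ for $|X|\le R_*/4$. So in the first line $u_\tau$ may be multiplied by a smooth function vanishing for $|X|\le R_*/8$ and equal to $1$ for $|X|\ge R_*/5$. The form norm of the product is $O(e^{-c/\tau})$. Also $\langle\Psi,(H+1)\Psi\rangle\le C/\tau_0$, by \eqref{ims}, \eqref{split} and Lemma~\ref{lem:entropy}. Hence the first line is $O(e^{-c/\tau}\tau_0^{-1/2})$.

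In the second line, \eqref{hole} and Proposition~\ref{prop:isolated} give
\[
|\cL(g_\tau\otimes\theta_0\Omega,\Phi)|\le C\||\cL|^{1/2}\Phi\|\le C\tau^{-1/2}(\tau/\tau_0)^{\Delta/2}.
\]
By \eqref{goto}, the charges of $g_\tau$ and $\Phi$ have norms at most $C\tau^{-1/4}$ and $C\tau^{-1/4}(\tau/\tau_0)^{\Delta/2}$. So the term $H_\alpha-H$ obeys the same bound, and so does $\mu N$.

Altogether $|F'(\tau)|\le C\tau^{-1/2}\tau_0^{-\Delta/2}$. We now fix $\tau_0$ small, independently of $\Lambda$, and conclude that
\begin{equation}\label{Flower}
|F(\tau)|\ge(c-C\sqrt{\tau_0})\,\tau_0^{-\Delta/2}\ge c'\qquad(0<\tau\le\tau_0).
\end{equation}

\emph{Step 3: return to the Gibbs state.} Since $T>0$, we have $B\Omega=e^{\cL/2T}(\Omega B)$. Thus $\Xi_\tau=\varphi_\tau(\cL)(\Omega B)$, where
\[
\varphi_\tau(x)=e^{(\tau-\tau_0+1/2T)x}\chi(\tau_0x).
\]
These functions form a bounded subset of $C_c^\infty(\R)$. Writing them as Fourier integrals gives $\Xi_\tau=\Omega B_\tau$ with $\|B_\tau\|\le C$. Multiplication on the right commutes with localisation, so
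\[
|F(\tau)|\le\tau^{-\Delta/2}\|e_\tau\eta\theta_0\iota\Omega B_\tau\|\le C\tau^{-\Delta/2}\|e_\tau\eta\theta_0\iota\Omega\|.
\]
Together with \eqref{Flower} this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U(\tau)=\int e^{-r^2/4\tau}\,\ud_rI_{n,m}(r,R)$. Then
\[
\|e_\tau\eta\theta_0\iota\Omega\|^2\le U(\tau)\le\|e_\tau\eta\theta_1\iota\Omega\|^2+e^{-c/\tau}.
\]
Proposition~\ref{prop:isolated}, with $B=1$ and $\varphi(0)=1$, gives $U(\tau)\le C\tau^\Delta$. For $T>0$, Proposition~\ref{prop:lower} gives $U(\tau)\ge c\tau^\Delta$. For every $M>0$,
\[
e^{-1/4}I_{n,m}(\sqrt\tau,R)\le U(\tau)\le I_{n,m}(M\sqrt\tau,R)+e^{-M^2/8}U(2\tau).
\]
Taking $M$ large proves (iii).

For $n'\ge n$ and $m'\ge m$ we have $P_{n,m}(r)\ge I_{n',m'}(r,R)$. Choosing $(n',m')$ to attain $\Delta^*_{n,m}$ gives the lower bounds in (i) and (ii). The upper bounds and the limit are Proposition~\ref{prop:upper}.

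Finally, \eqref{local} with $w=1$ bounds the mean number of particles in every ball of radius $1/2$. So the laws are tight on the space of counting measures with the vague topology. The quantities $L(\tau)$ and $\|e_\tau\eta\theta_q\iota\Omega\|^2$ are expectations of bounded continuous functions on that space. Their bounds, and the integrated form of \eqref{mono} with the power bound on $\epsilon$, therefore pass to limit points. Statements (i)--(iii) were deduced from these alone.
\end{proof}

\section{Applications and concluding remarks}\label{sec:end}

The exact solution of the trapped three-body problem \cite{WC1} gives $\Delta_{2,1}=s+\frac52$ with $s=1.772724\ldots$. Theorem~\ref{thm:main}(iii) then reads
\[
c\,r^{2s+5}\le I_{2,1}(r,R)\le C\,r^{2s+5},\qquad 2s+5=8.545\ldots
\]
This holds for the infinite gas at every scattering length, chemical potential and positive temperature. Free fermions would give the exponent $11$. Three of the powers of $r$ come from fixing the position of the centre of mass. The remaining exponent $2s+2$ is the one in the definition of the three-body contact \cite{WL,Heintze}.

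If the triple is not required to be isolated, the lower bound $P_{2,1}(r)\ge c\,r^{2s+5}$ still holds, and the exact exponent is $2\Delta^*_{2,1}$. The asymptotics $P_{2,1}(r)\sim\mathcal C_{2,1}r^{2s+5}$, with $0<\mathcal C_{2,1}<\infty$, follow as soon as every larger cluster has trap energy above $\Delta_{2,1}$. By Corollary~\ref{cor:energy} this involves only finitely many few-body energies. Numerically it holds with room to spare, the closest competitor being $\Delta_{2,2}\approx5.01$ \cite{BSG,DB}. We have not proved it. What the theorem establishes is that nothing else about the gas enters the exponent.

At $T=0$ the upper bounds are proved, as is the existence of the contacts under the hypothesis of (ii). Their positivity is not, since Step 3 above uses $T>0$. Some restriction is necessary there, because the ground state may be the vacuum or fully polarised. It would be interesting to prove that $\mathcal C_{2,1}>0$ in the ground state of the balanced gas, where the measured value is an order of magnitude smaller than in the non-degenerate regime \cite{Heintze}.

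\appendix
\section{The quadratic form and the localisation formulas}\label{app}

\paragraph{Closability.} On antisymmetric charges, $\mathcal T\ge c\|\xi\|^2$ by \cite[(3.6)]{Goto}. Also $\mathcal T$ is the form of a symmetric operator on the charges with $\hat\xi\in C_c^\infty$, which are dense in $H^{1/2}$. So $\mathcal T$ is closable in $L^2$. Since $G\gamma^*\xi\notin H^1$ for $0\ne\xi\in L^2$, the form $Q$ is closable. By \eqref{goto}, so is $Q_\alpha$, with the same form domain. The estimates of Section~\ref{sec:tools} extend to the closure.

\paragraph{A core.} Let $r_{ij}=|z_i-z_j|$. Let $\cD_0$ consist of the functions $\phi+\sum\zeta_{ij}/r_{ij}$, where $\phi$ and $\zeta_{ij}$ are Lipschitz with compact support, and the support of $\zeta_{ij}$ meets no coincidence hyperplane other than $\{z_i=z_j\}$. For such a coefficient $\zeta$, with $\xi_{ij}=8\pi\gamma_{ij}\zeta$, Hardy's inequality gives
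\[
\|(\Hf+1)(\zeta/r_{ij})-\gamma_{ij}^*\xi_{ij}\|_{H^{-1}}\le C\big\|(|\zeta|+|\nabla\zeta|)/r_{ij}\big\|.
\]
So $\cD_0\subset\cD$, and mollifying the coefficients gives convergence in $\cD$. Functions vanishing near subspaces of codimension three are dense in $H^1$ and in $H^{1/2}$, so $\cD_0$ is dense in $\cD$. It is invariant under multiplication by Lipschitz functions.

Let $U_\varepsilon$ be the set of points at distance more than $\varepsilon$ from all coincidence hyperplanes. For smooth coefficients, Green's formula gives the local expression
\begin{equation}\label{robin}
Q[\psi]=\lim_{\varepsilon\to0}\Big(\int_{U_\varepsilon}|\nabla\psi|^2-\frac1\varepsilon\int_{\partial U_\varepsilon}|\psi|^2\Big).
\end{equation}
In particular $Q$ is local and homogeneous under dilations.

\begin{proof}[Proof of Lemma~\ref{lem:ims}]
By \eqref{robin} and mollification, every real Lipschitz $f$ and every $\psi\in\cD_0$ satisfy
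\[
Q_\alpha[f\psi]=\re Q_\alpha(f^2\psi,\psi)+\||\nabla f|\psi\|^2.
\]
If a core function vanishes near the hyperplanes joining $X$ to $Y$, then \eqref{robin} splits into the sum of the forms in $X$ and in $Y$. Summing over the subsets $X$ proves (i) on the core.

Apply the last display to a bounded symmetric $f$ and to $(1+\sup f^2-f^2)^{1/2}$, and use $Q\ge0$. This shows that multiplication by $f$ is bounded in the form norm. Hence (i) extends to the closure.

For (ii) we may assume, by density and multiplication by cut-offs, that $v$ and $\chi$ are core functions. Their product may fail to be a core function, because it is singular where a pair in $X$ and a pair in $Y$ collide simultaneously. Let $d$ be the larger of the distances of $X$ and of $Y$ from their respective hyperplanes. Let $f_\varepsilon=\sin\beta_\varepsilon(d)$, where $\beta_\varepsilon$ increases linearly in $\ln d$ from $0$ at $d=\varepsilon^2$ to $\pi/2$ at $d=\varepsilon$.

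Then $\iota^*(f_\varepsilon\,v\otimes\chi)$ is a core function. It satisfies the identities in (ii), because its terms have disjoint supports and $Q_\alpha$ is local. Moreover,
\[
\int|\nabla\beta_\varepsilon|^2|v\otimes\chi|^2\le\frac C{\ln^2\varepsilon}\int_{\varepsilon^2}^\varepsilon\frac{\ud s}s\longrightarrow0.
\]
The localisation formula for $\sin\beta_\varepsilon$ and $\cos\beta_\varepsilon$ now shows that $f_\varepsilon\,v\otimes\chi$ is bounded in the form norm. It converges to $v\otimes\chi$ in $L^2$, hence weakly in the form domain, and (ii) follows.
\end{proof}

\begin{proof}[Proof of \eqref{heat}]
Let $\phi$ be a core function with smooth coefficients. The normal derivative of $e_\tau$ on $\partial U_\varepsilon$ is $O(\varepsilon)$. So \eqref{robin} gives, first for core functions $\psi$ and then on the whole form domain,
\[
Q(\phi,e_\tau\psi)=Q(e_\tau\phi,\psi)+\langle(2\nabla e_\tau\cdot\nabla+\nabla^2e_\tau)\phi,\psi\rangle.
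\]
Take $\psi=g_\tau$ and use $O_\tau g_\tau=(\Delta/2\tau)g_\tau$. The terms in $|X|^2$ cancel, and we find
\[
Q(\phi,u_\tau)=\frac1{2\tau}\big\langle\big(\Delta-\tfrac{3k}2-X\cdot\nabla\big)\phi,u_\tau\big\rangle.
\]
Since $u_\tau(X)=\tau^{-\Delta/2-3k/4}u_1(X/\sqrt\tau)$, the right side equals $-\frac{\ud}{\ud\tau}\langle\phi,u_\tau\rangle$. The integrated identity extends by density to all $\phi$ in the form domain.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} H.~Bethe and R.~Peierls, Proc. R. Soc. Lond. A 148 (1935), 146.
\bibitem{BSG} D.~Blume, J.~von Stecher and C.~H.~Greene, Phys. Rev. Lett. 99 (2007), 233201.
\bibitem{CDFMT} M.~Correggi, G.~Dell'Antonio, D.~Finco, A.~Michelangeli and A.~Teta, \emph{A class of Hamiltonians for a three-particle fermionic system at unitarity}, arXiv:1505.04132.
\bibitem{DB} K.~M.~Daily and D.~Blume, Phys. Rev. A 81 (2010), 053615.
\bibitem{DFT} G.~Dell'Antonio, R.~Figari and A.~Teta, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994), 253.
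\bibitem{DL} F.~J.~Dyson and A.~Lenard, J. Math. Phys. 8 (1967), 423.
\bibitem{FV} M.~Fannes and A.~Verbeure, Commun. Math. Phys. 55 (1977), 125.
\bibitem{Feller} W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed., Wiley, 1971.
\bibitem{FT} D.~Finco and A.~Teta, \emph{Remarks on the Hamiltonian for the fermionic unitary gas model}, Rep. Math. Phys. 69 (2012), 131.
\bibitem{Goto} Y.~Goto, \emph{Stability and thermodynamic limit of $N+M$ fermion systems with point interactions}, arXiv:2612.22150.
\bibitem{Heintze} C.~Heintze et al., \emph{The three-body contact of the unitary Fermi gas}, arXiv:2612.31312.
\bibitem{Lewin} M.~Lewin, J. Funct. Anal. 260 (2011), 3535.
\bibitem{MO1} A.~Michelangeli and A.~Ottolini, \emph{On point interactions realised as Ter-Martirosyan--Skornyakov Hamiltonians}, arXiv:1606.05222.
\bibitem{MO2} A.~Michelangeli and A.~Ottolini, \emph{Multiplicity of self-adjoint realisations of the $(2+1)$-fermionic model of Ter-Martirosyan--Skornyakov type}, arXiv:1711.06762.
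\bibitem{MF} R.~A.~Minlos and L.~D.~Faddeev, Sov. Phys. Dokl. 6 (1962), 1072.
\bibitem{MS1} T.~Moser and R.~Seiringer, \emph{Stability of a fermionic $N+1$ particle system with point interactions}, Commun. Math. Phys. 356 (2017), 329.
\bibitem{MS2} T.~Moser and R.~Seiringer, \emph{Stability of the $2+2$ fermionic system with point interactions}, arXiv:1801.07925.
\bibitem{NS} Y.~Nishida and D.~T.~Son, \emph{Nonrelativistic conformal field theories}, Phys. Rev. D 76 (2007), 086004.
\bibitem{PSS} D.~S.~Petrov, C.~Salomon and G.~V.~Shlyapnikov, Phys. Rev. Lett. 93 (2004), 090404.
\bibitem{Poon} C.-C.~Poon, Comm. Partial Differential Equations 21 (1996), 521.
\bibitem{Ruelle} D.~Ruelle, Commun. Math. Phys. 18 (1970), 127.
\bibitem{STM} G.~V.~Skornyakov and K.~A.~Ter-Martirosyan, Sov. Phys. JETP 4 (1957), 648.
\bibitem{Tan04} S.~Tan, \emph{Short range scaling laws of quantum gases with contact interactions}, arXiv:cond-mat/0412764.
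\bibitem{WC1} F.~Werner and Y.~Castin, Phys. Rev. Lett. 97 (2006), 150401.
\bibitem{WC2} F.~Werner and Y.~Castin, Phys. Rev. A 74 (2006), 053604.
\bibitem{WL} F.~Werner and X.~Leyronas, \emph{Three-body contact for fermions. I. General relations}, arXiv:2211.09765.
\end{thebibliography}

\end{document}
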